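# Gaussian and bootstrap approximation of order 1/n for curved confidence sets, and lattice points in convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_1,\dots,X_n$ be i.i.d. random vectors with moments of all orders, and let $\phi$ be a smooth $\mathbb R^q$-valued function vanishing at their expectation. For $q\ge 2401$ and any smooth norm with positively curved unit sphere, we show that the law of $\sqrt n\|\phi(\bar X)\|$ is within $O(1/n)$ of its Gaussian limit in Kolmogorov distance. The order is optimal, and no Cramér condition is imposed. It follows that bootstrap confidence sets for spectral projectors of a covariance matrix have coverage error $O(1/n)$, also for discrete data. The same argument shows that a smooth, positively curved convex body $\Omega\subset\mathbb R^d$, $d\ge2401$, dilated by $R$, contains $R^d|\Omega|+O(R^{d-2})$ lattice points. The main tool is a comparison inequality, across scales, for bilinear exponential sums over thin slabs.

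**Keywords:** bootstrap, spectral projectors, central limit theorem, anti-concentration, lattice point problem.

## 1. Introduction

Let $\mathbf P$ be a spectral projector of a covariance matrix and $\widehat{\mathbf P}$ its sample version. A confidence set for $\mathbf P$ requires the quantiles of $n\|\widehat{\mathbf P}-\mathbf P\|_2^2$. Naumov, Spokoiny and Ulyanov [19] estimate them by a weighted bootstrap. For Gaussian data they bound the coverage error by $n^{-1/2}$, up to logarithms and explicit spectral factors. Jirak and Wahl [14] treat non-Gaussian data. Both papers replace the loss by a quadratic form and absorb the remainder by anti-concentration, which already costs $n^{-1/2}$.

Formal expansions predict the order $1/n$, because the first correction is odd. Under Cramér's condition such predictions are theorems [4, 12]. That condition excludes all discrete data, and it excludes the resampling law of Efron's bootstrap. Without it the question is arithmetic, since for lattice data one has to count lattice points in a curved region.

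Over all convex sets the order $n^{-1/2}$ cannot be improved; see Ling [15] and Zhilova [23] for the sharp dependence on the dimension. For balls in $\mathbb R^d$, Esseen [5] obtained $n^{-d/(d+1)}$, and Matthes [16] extended this rate to smooth, positively curved bodies. The order $1/n$ was reached for quadratic forms by Bentkus and Götze [2] for $d\ge9$ and by Götze and Zaitsev [9] for $d\ge5$. A recent bound in terms of the effective rank is given in [18]. These $1/n$ results need the statistic to be exactly quadratic. Even for the multinomial likelihood ratio, the bounds we know have the form $n^{-1+\mu}$ with $\mu>0$ [22], unless the statistic is randomized [20].

The lattice point problem is in the same state. The expected remainder $O(R^{d-2})$ is known for ellipsoids [1, 8]. For general smooth bodies with positive curvature, Hlawka's exponent $d-2+2/(d+1)$ [13] was lowered by Müller [17], among others. The best exponent we know of is due to Guo [11]:
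$$d-2+\frac{d^2+3d+8}{d^3+d^2+5d+4}.$$

This paper removes the restriction to quadratic forms in large dimension. Its contributions are:

- the optimal rate $1/n$ for smooth norms of smooth statistics, with no regularity assumption on the law of the data;
- coverage error $O(1/n)$ for the bootstrap of [19] and for Efron's bootstrap;
- the optimal remainder $O(R^{d-2})$ in the lattice point problem for smooth convex bodies in dimension at least $2401$.

Several ingredients are borrowed. We use Weyl-type symmetrization as in Götze [7], and the idea of Bentkus and Götze [1, 2] of separating the peaks of a characteristic function by a multiplicative inequality. We prove that inequality by Ginibre's duplication of variables [6]; its analogue for lattice Gaussians is due to Regev and Stephens-Davidowitz [21]. Our slabs resemble the Bohr sets of local quadratic Fourier analysis [10]. The step we believe to be new is Lemma 4.5, which averages over the normal of the surface in order to pass from one scale to the next.

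Section 2 states the results and Section 3 proves them. Section 4 establishes the inequalities for slabs, and Appendix A contains three standard facts.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_2$ for the Frobenius norm and $B(x,\delta)$ for a Euclidean ball. The Fourier transform of a measure is $\hat\mu(\theta)=\int e^{i\langle\theta,u\rangle}\mu(du)$. The relation $a\lesssim b$ means $a\le Cb$. Constants may depend on the dimension and on the fixed data of the problem, but not on $n$, $R$ or $L$. A quantity is *negligible*, or $O(R^{-\infty})$, if it is $O(R^{-N})$ for every $N$.

## 2. Procedure and main results

### 2.1. Setup and problem

Let $X,X_1,\dots,X_n$ be i.i.d. in $\mathbb R^d$, with sample mean $\bar X$. We assume the following.

**(A1)** $X$ has finite moments of all orders.

**(A2)** The measurable map $\phi:\mathbb R^d\to\mathbb R^q$ is $C^\infty$ near $a=\mathbb EX$, satisfies $\phi(a)=0$, and $\Gamma=\operatorname{Cov}(D\phi(a)X)$ is nonsingular.

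**(A3)** The unit sphere of the norm $\|\cdot\|$ on $\mathbb R^q$ is $C^\infty$ and has positive Gaussian curvature.

The problem is to compare $\sqrt n\|\phi(\bar X)\|$ with $\|\xi\|$, where $\xi\sim\mathcal N(0,\Gamma)$.

### 2.2. Bootstrap procedure

Let $Y,Y_1,\dots,Y_n$ be i.i.d. centered vectors in $\mathbb R^p$ with covariance $\Sigma$. Fix an eigenvalue $\sigma_0$ of $\Sigma$ with multiplicity $\mathfrak m$ and projector $\mathbf P$. Let $\mathbf C$ be the pseudoinverse of $\sigma_0I-\Sigma$. Put
$$\widehat\Sigma=\frac1n\sum_{i=1}^n Y_iY_i^{\mathsf T},\qquad \Sigma^\circ=\frac1n\sum_{i=1}^n w_iY_iY_i^{\mathsf T}.$$
The weights are independent of the data. They are either i.i.d. $\mathcal N(1,1)$, as in [19], or Efron's multinomial weights.

Let $\widehat{\mathbf P}$ and $\mathbf P^\circ$ be the projectors of $\widehat\Sigma$ and $\Sigma^\circ$ for the eigenvalues with the same indices as $\sigma_0$. With $\mathbb P^\circ$ the probability given the data, define
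$$\gamma_\alpha^\circ=\min\{\gamma\ge0:\ \mathbb P^\circ(n\|\mathbf P^\circ-\widehat{\mathbf P}\|_2^2>\gamma)\le\alpha\}.$$
The confidence set consists of the projectors $\mathbf P'$ with $n\|\widehat{\mathbf P}-\mathbf P'\|_2^2\le\gamma_\alpha^\circ$.

### 2.3. Main results

**Theorem 2.1.** *Assume (A1)–(A3) and $q\ge2401$. Then*
$$\sup_{t\ge0}\big|\mathbb P(\sqrt n\,\|\phi(\bar X)\|\le t)-\mathbb P(\|\xi\|\le t)\big|\le \frac Cn .$$
*If $\operatorname{Cov}X$ is nonsingular, $C$ depends only on $d$, the norm, bounds for $(\operatorname{Cov}X)^{-1}$, $\Gamma^{-1}$ and finitely many central moments of $X$, the radius of a ball about $a$ on which $\phi$ is smooth, and bounds for finitely many derivatives of $\phi$ on that ball.*

**Remark 2.1.** The order is optimal. If $X$ is uniform on $\{-1,1\}^d$, then $n|\bar X|^2$ takes values in $n^{-1}\mathbb Z$ and has atoms of mass at least $c/n$.

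**Remark 2.2.** Consider a multinomial law with $q+1\ge2402$ cells of positive probability. By the Morse lemma, the likelihood ratio statistic and every power divergence statistic have the form $n|\phi(\bar X)|^2$ near the true probabilities. Their null distributions are therefore within $O(1/n)$ of $\chi^2_q$.

**Theorem 2.2.** *Let $Y$ have moments of all orders. Suppose that $q=\mathfrak m(p-\mathfrak m)\ge2401$ and that the covariance of $\mathbf CYY^{\mathsf T}\mathbf P$ has rank $q$. Then, for either choice of weights and each $\alpha\in(0,1)$,*
$$\big|\alpha-\mathbb P(n\|\widehat{\mathbf P}-\mathbf P\|_2^2>\gamma_\alpha^\circ)\big|\le \frac Cn,$$
*where $C$ depends on $\alpha$ and the law of $Y$.*

The rank condition holds whenever the support of $Y$ lies in no quadric, for example when it contains a product of three-point sets.

**Theorem 2.3.** *Let $\Omega\subset\mathbb R^d$ be a bounded domain with $C^\infty$ boundary. Suppose that at least $2400$ principal curvatures are nonzero at each boundary point. Then, uniformly in $z\in\mathbb R^d$,*
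$$\#\{\mathbb Z^d\cap(R\Omega+z)\}=R^d|\Omega|+O(R^{d-2}),\qquad R\to\infty.$$

**Remark 2.3.** Theorem 2.3 covers all smooth convex bodies with positive curvature in dimension $d\ge2401$. The exponent is optimal for a centered ball, whose count is constant while $R^2$ lies between consecutive integers.

**Remark 2.4.** The threshold $2401$ has not been optimized, and it is far from the value $5$ known for ellipsoids. Unlike those of [18, 19], our constants depend on the dimension.

## 3. Proofs

All three theorems rest on one local estimate, Proposition 3.1. We smooth the indicator of $\{F\le0\}$ and split it into three frequency ranges. Low frequencies give the Gaussian or volume term. Intermediate frequencies are removed by symmetrization. For high frequencies we confine the symmetrized variables to slabs parallel to the tangent plane and apply Theorem 4.6.

### 3.1. The local estimate

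Let $X$ be centered, with law $\nu$, nonsingular covariance and all moments finite. Put $r=2400$. We use two conditions.

**(F)** The function $f$ is smooth on $B(x_0,\delta)$, its derivatives of each order are bounded, and $|\nabla f|\ge\delta$. With
$$b=\nabla f/|\nabla f|,\qquad \Pi=I-bb^{\mathsf T},\qquad Q=\nabla^2f,$$
the matrix $\Pi Q\Pi$ has at least $r$ eigenvalues of modulus at least $\delta$ at each point.

**(M)** The measure $\lambda$ has the following property. For every integer $m\le R^{4/3}$ there is a measure $\lambda_m$ of total mass at most $R^{3d}$ such that $\lambda=\lambda_m*\nu^{*2m}$ on $RB(x_0,\delta)$, and $\lambda_m(B(y,1))\le\Lambda$ for $y\in RB(x_0,\delta)$.

Let $R$ be large, and set
$$F(y)=R^2f(y/R),\qquad L=R^{1/8}.$$
Let $\Phi$ be either of the functions $\Phi_\pm$ of Lemma A.1. Fix an even Schwartz function $\zeta$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. With $\zeta_a(s)=a\zeta(as)$, define
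$$\Phi^0=\Phi*\zeta_{R^{-9/8}},\qquad k_1=\Phi*\zeta_{1/L}-\Phi^0,\qquad k_2=\Phi-\Phi*\zeta_{1/L},\qquad k=k_1+k_2 .$$
Then $k_j(s)=\int e^{i\alpha s}a_j(\alpha)\,d\alpha$ with $|a_j(\alpha)|\lesssim1/|\alpha|$. The support of $a_1$ lies in $R^{-9/8}\le|\alpha|\le2/L$, and that of $a_2$ in $1/L\le|\alpha|\le1$. For all $N$ and $j$,
$$|k_2'|\lesssim1,\quad |k_2(s)|\lesssim(1+|s|/L)^{-N},\quad |k(s)|\lesssim(1+|s|R^{-9/8})^{-N},\quad |(\Phi^0)^{(j)}|\lesssim R^{-9j/8}.\tag{3.1}$$

**Proposition 3.1.** *Assume (F) and (M), and let $w$ be smooth and supported in $B(x_0,\delta/4)$. Then*
$$\Big|\int w(y/R)\,k(F(y))\,\lambda(dy)\Big|\lesssim\Lambda R^{d-2}+O(R^{-\infty}).$$

The proof uses the following objects. For an independent copy $X'$ of $X$, put
$$\Psi(\theta)=\tfrac12\mathbb E\big(1-\cos\langle\theta,X-X'\rangle\big)=\tfrac12\big(1-|\hat\nu(\theta)|^2\big).$$
Then $|\hat\nu|\le e^{-\Psi}$. For $L\ge1$, let $\pi_L$ be the symmetric compound Poisson law with $\hat\pi_L=e^{-L^2\Psi}$. The *slab measure* at $x$ is the probability measure
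$$\mu_{L,x}(du)=Z_L(x)^{-1}\exp\{-\tfrac12L^{12}\langle b(x),u\rangle^2\}\,\pi_L(du).$$
It lives essentially on $|u|\lesssim L$, $|\langle b(x),u\rangle|\lesssim L^{-6}$. Define
$$\psi_L(x,\alpha)=\int\hat\mu_{L,x}(\alpha Q(x)u)\,\mu_{L,x}(du),\qquad \psi_L^0(x,\alpha)=\int\hat\pi_L(\alpha Q(x)u)\,\pi_L(du),$$
and
$$J_L(x)=L^{-2}+\int_{1/L}^1\psi_L(x,\alpha)^{1/4}\,\frac{d\alpha}\alpha .$$
The functions $\psi_L$ and $\psi_L^0$ are even in $\alpha$, with values in $(0,1]$.

### 3.2. Intermediate frequencies

Fix $\alpha$ with $R^{-9/8}\le|\alpha|\le2/L$. Put $\ell=|\alpha|^{-9/16}$ and $m=\lceil\ell^2\rceil\le R^{4/3}$. Let $U,V$ be independent with law $\nu^{*m}$. By (M),
$$\int w(y/R)e^{i\alpha F(y)}\lambda(dy)=\int\mathbb E\big[w((y+U+V)/R)\,e^{i\alpha F(y+U+V)}\big]\lambda_m(dy).$$
All moments of $U/\ell$ and $V/\ell$ are bounded. Hence the points $y\notin RB(x_0,\delta/2)$ give a negligible contribution.

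For any other $y$, let $F_2$ be the quadratic Taylor polynomial of $F$ at $y$, and put
$$\omega(z)=w((y+\ell z)/R)\exp\{i\alpha(F-F_2)(y+\ell z)\}.$$
We have $|\alpha|\ell^3/R\le R^{-1/5}$ and $\ell/R\le R^{-1/3}$. On $|z|\le R^{1/50}$, the derivatives of $\omega$ of order $j$ are therefore $O(R^{-j/15})$. So $\omega((U+V)/\ell)$ can be replaced by a Taylor polynomial of fixed degree with bounded coefficients, at a cost $O(R^{-3})$ in the expectation.

Each monomial in $(U/\ell,V/\ell)$ is a product of a function of $U$ and a function of $V$, both bounded in $L^2$. The only mixed term of $F_2(y+U+V)$ is $\langle U,Q(y/R)V\rangle$. Since $|\alpha|\le\ell^{-4/3}$ and $|\alpha|\ell^2\gtrsim R^{1/64}$, Lemmas 4.2 and 4.3(a) bound the expectation by
$$C\psi^0_\ell(y/R,\alpha)^{1/4}+CR^{-3}\lesssim R^{-r/256}+R^{-3}\lesssim R^{-3}.$$
Finally, $\lambda_m(RB(x_0,\delta/2))\lesssim\Lambda R^d$ and $\int|a_1|\lesssim\log R$. This proves the bound of Proposition 3.1 for $k_1$.

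### 3.3. High frequencies

Now take $m=\lceil L^2\rceil$, and again let $U,V$ be independent with law $\nu^{*m}$. We must bound $\int I\,d\lambda_m$, where
$$I(y)=\mathbb E\big[w((y+U+V)/R)\,k_2(F(y+U+V))\big].$$
Points $y\notin RB(x_0,\delta/3)$ are negligible. Fix any other $y$ and any $x$ with $|Rx-y|\le1$. We claim that
$$|I(y)|\lesssim Z_L(x)J_L(x)\,(1+R|f(x)|/L)^{-2}+O(R^{-\infty}).\tag{3.2}$$

For $K\in\{1,2,4,\dots\}$ and $i\in\mathbb Z$, let $A_{K,i}$ be the set of $u$ satisfying
$$iL^{-6}\le\langle b(x),u\rangle<(i+1)L^{-6},\qquad K/2<\max(1,|u|/L)\le K.$$
Split the expectation according to the events $\{U\in A_{K_1,i},\,V\in A_{K_2,j}\}$, and write $K=\max(K_1,K_2)$. The events with $K>L$ have negligible total probability.

Let $K\le L$. Since $RL^{-6}=L^2$, Taylor's formula at $Rx$ gives, on such an event,
$$F(y+U+V)=|\nabla f(x)|\,L^2\,(i+j-j_0)+O(K^2L^2).$$
Here the real number $j_0$ depends only on $x$ and $y$. Also $F(y+U+V)=R^2f(x)+O(KRL)$. Consequently $|F(y+U+V)|\ge L^2$ unless
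$$|i+j-j_0|\lesssim K^2\qquad\text{and}\qquad R|f(x)|/L\lesssim K.\tag{3.3}$$
By (3.1), the events that violate (3.3) contribute a negligible amount.

On each remaining event, replace $w$ by the constant $w(x)$ and $F$ by its quadratic Taylor polynomial at $Rx$. This changes the integrand by $O(K^3L^3/R)=O(K^3L^{-5})$. We apply Lemma 4.2 with $\alpha=0$ to this error. For the main term we insert the Fourier representation of $k_2$ and apply Lemma 4.2 for each $\alpha$. Altogether the event contributes at most
$$CK^3Z_L(x)J_L(x)\,\{\mathbb P(U\in A_{K_1,i})\,\mathbb P(V\in A_{K_2,j})\}^{1/2}.$$
By (3.3), the sum $i+j$ takes $O(K^2)$ values. The Cauchy–Schwarz inequality and the moment bounds show that the square roots, summed over $i$ and $j$, are $O(K^{2-N})$ for every $N$. Summing over $K_1,K_2$ subject to (3.3) gives (3.2).

Average (3.2) over $Rx\in B(y,1)$ and integrate against $\lambda_m$. Let $\varsigma$ be surface measure on $\mathcal S_s=\{f=s\}\cap B(x_0,\delta/2)$. Condition (M), the coarea formula and Theorem 4.6 give, up to a negligible term,
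$$\int|I|\,d\lambda_m\lesssim\Lambda R^d\int\frac{ds}{(1+R|s|/L)^2}\int_{\mathcal S_s}Z_LJ_L\,d\varsigma\lesssim\Lambda R^d\cdot\frac LR\cdot L^{-9}=\Lambda R^{d-2}.$$
This completes the proof of Proposition 3.1. ∎

### 3.4. Proof of the main result

Translate $X$ and restrict to the span of its support, so that $a=0$ and $\operatorname{Cov}X$ is nonsingular. Complete $\phi$ by linear coordinates to a local diffeomorphism $\tilde\phi$ of $\mathbb R^d$. Outside a small ball, interpolate between $\tilde\phi$ and its linear part. This changes the probabilities by $O(n^{-\infty})$. We may thus assume that $\tilde\phi$ is a global diffeomorphism and that all derivatives of $\tilde\phi$ and $\tilde\phi^{-1}$ are bounded.

Since $\mathbb P(\|\xi\|\le n^{-1/4})+\mathbb P(\|\xi\|>n^{1/6})\lesssim1/n$, monotonicity reduces the theorem to $n^{-1/4}\le t\le n^{1/6}$. Put
$$R=t\sqrt n\in[n^{1/4},n^{2/3}],\qquad G(y)=n\phi(y/n),\qquad f(x)=\vartheta(\|G(Rx)\|/R).$$
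Here $\vartheta$ is smooth and nondecreasing, equals $s-1$ on $[2/3,4/3]$, and is constant on $[0,1/2]$ and on $[2,\infty)$. With $M=\sum X_i$, the event in the theorem is $\{F(M)\le0\}$.

The map $x\mapsto G(Rx)/R$ has a bounded, uniformly surjective derivative. Its higher derivatives are $O(R/n)=O(n^{-1/3})$. Thus $f$ has uniformly bounded derivatives. On $\{|f|\le1/4\}$ its Hessian is $D\phi^{\mathsf T}(\nabla^2\|\cdot\|)D\phi+O(n^{-1/3})$. By (A3), its restriction to the tangent space has $q-1\ge r$ eigenvalues bounded away from zero. So, for a small fixed $\delta$ and large $n$, condition (F) holds on every ball of radius $\delta$ centered in $\{|f|\le1/8\}$.

Cover $\{|f|\le1/8,\ |x|\le n/R\}$ by polynomially many balls $B(x_j,\delta/4)$ with centers in this set. Choose them so that the balls $B(x_j,\delta)$ lie in $\{|f|\le1/4\}$ and have bounded overlap. Take a subordinate partition of unity $w_j$ with uniformly bounded derivatives.

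Let $\varpi$ and $e_n$ be as in Lemma A.2. Condition (M) holds on the $j$th ball with
$$\lambda=\nu^{*n},\qquad \lambda_m=\nu^{*(n-2m)},\qquad \Lambda_j=C\sup_{RB(x_j,\delta)}\varpi .$$
On $RB(x_j,\delta)$ we have $|y|\gtrsim R$, so $\varpi$ varies there by a bounded factor. The bi-Lipschitz change of variables $y\mapsto n\tilde\phi(y/n)$ now gives
$$\sum_j\Lambda_jR^{d-2}\lesssim R^{-2}\int_{\|G\|\le2R}\varpi\,dy\lesssim\frac{\min(1,t^q)}{t^2n}\le\frac1n.\tag{3.4}$$

We make four comparisons. In the first, third and fourth, the regions $|f|>1/8$ and $|y|>n$ are negligible by (3.1), Lemma A.1 and the moment assumption.

1. Proposition 3.1 and (3.4) give $\mathbb E\Phi(F(M))=\mathbb E\Phi^0(F(M))+O(1/n)$.

2. By (3.1), the derivatives of $\Phi^0(F)$ of order $j$ are $O(R^{-j/8})$. Lemma A.2 gives $\mathbb E\Phi^0(F(M))=\int\Phi^0(F)e_n\,dy+O(1/n)$.

3. The integral $\int k(F)e_n\,dy$ is negligible. Indeed, on each ball the phase $\alpha F$ has gradient of size $|\alpha|R\ge R^{-1/8}$, while $w_j(y/R)e_n(y)$ varies on the scale $\min(R,\sqrt n)\ge R^{3/4}$. Repeated integration by parts applies.

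4. The coarea formula, Lemma A.1 and (3.4) give $\int\Phi(F)e_n\,dy=\int_{F\le0}e_n\,dy+O(1/n)$.

Applying these to both $\Phi_-$ and $\Phi_+$, we obtain
$$\mathbb P(F(M)\le0)=\int_{\|G\|\le R}e_n\,dy+O(1/n).$$
Lemma A.3 finishes the proof. Each negligible term was needed only to a fixed order, so only finitely many moments and derivatives enter the constant. ∎

### 3.5. Proof of Theorem 2.3

Choose a smooth $f$ that is negative in $\Omega$, positive outside its closure, and equal to the signed distance near $\partial\Omega$. By compactness, $\partial\Omega$ is covered by finitely many balls $B(x_j,\delta/8)$ such that (F) holds on each $B(x_j,\delta)$.

Let $\lambda$ be counting measure on $\mathbb Z^d-z$, and let $\nu$ be uniform on $\{-1,0,1\}^d$. Since $\lambda*\nu=\lambda$, condition (M) holds with $\Lambda\lesssim1$ and with $\lambda_m$ the restriction of $\lambda$ to $B(0,R^2)$.

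Let $w_0\ge0$ be smooth, compactly supported, and equal to $1$ near $\overline\Omega$. The count lies between the two integrals $\int w_0(y/R)\Phi_\pm(F)\,d\lambda$. By Proposition 3.1 and (3.1), replacing $\Phi_\pm$ by the corresponding $\Phi^0$ costs $O(R^{d-2})$.

The resulting integrand has derivatives $O(R^{-j/8})$ of order $j$. By Poisson summation, $\lambda$ may be replaced by Lebesgue measure with negligible error. As in steps 3 and 4 above, the Lebesgue integral is $R^d|\Omega|+O(R^{d-2})$. ∎

### 3.6. Proof of Theorem 2.2

For symmetric $A$ near $\Sigma$, the projector $\mathcal P(A)$ with the chosen indices is smooth in $A$, and $\mathcal P(tA)=\mathcal P(A)$ for $t$ near $1$. For a rank-$\mathfrak m$ projector $P'$ near $\mathbf P$, put
$$\varphi(P')=\sqrt2\,(I-\mathbf P)P'\mathbf P\,(\mathbf PP'\mathbf P)^{-1/2},$$
with the inverse taken on the range of $\mathbf P$. This map takes values in a fixed $q$-dimensional space, and
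$$\|\varphi(P')\|_2^2=2\operatorname{Tr}(\mathbf P-\mathbf PP'\mathbf P)=\|P'-\mathbf P\|_2^2.$$

Choose orthogonal matrices $O_A$, smooth in $A$, with $O_\Sigma=I$ and $O_A\mathbf PO_A^{\mathsf T}=\mathcal P(A)$. Set $\phi_A(A')=\varphi(O_A^{\mathsf T}\mathcal P(A')O_A)$. Then $\|\phi_A(A')\|_2=\|\mathcal P(A')-\mathcal P(A)\|_2$. The derivative of $\phi_\Sigma$ at $\Sigma$ is $H\mapsto\sqrt2\,\mathbf CH\mathbf P$, so (A2) holds with a nonsingular $\Gamma$.

Given the data, $\Sigma^\circ$ is distributed as a mean of $n$ i.i.d. matrices with expectation $\widehat\Sigma$. Their law is Gaussian in the first scheme and empirical in the second. In both schemes the corresponding matrix $\widehat\Gamma$ is the empirical second moment of $D\phi_{\widehat\Sigma}(\widehat\Sigma)[Y_iY_i^{\mathsf T}]$, because $D\phi_A(A)[A]=0$. Thus $\widehat\Gamma$ is a smooth function of the mean $\bar W$ of the vectors $W_i=(Y_iY_i^{\mathsf T},(Y_iY_i^{\mathsf T})^{\otimes2})$.

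Work in the linear span of the support of $YY^{\mathsf T}$ for Gaussian weights, and in its affine hull for Efron's weights. By Chebyshev's inequality, with probability $1-O(1/n)$ all the quantities that determine the constant in Theorem 2.1 are bounded for the bootstrap law.

Let $z(\alpha,\Gamma)$ be the upper $\alpha$-quantile of the Euclidean norm of an $\mathcal N(0,\Gamma)$ vector. It is smooth in both arguments, by the implicit function theorem. On the event just described, Theorem 2.1 gives
$$\sqrt{\gamma_\alpha^\circ}=z(\alpha,\widehat\Gamma)\,(1+O(1/n)).$$
Now apply Theorem 2.1 to the smooth function $\bar W\mapsto\phi_\Sigma(\widehat\Sigma)/z(\alpha,\widehat\Gamma)$ at $t=1\pm C/n$. Since $\phi_\Sigma(\Sigma)=0$, its Gaussian limit is $\xi/z(\alpha,\Gamma)$. Both exceedance probabilities are therefore $\alpha+O(1/n)$. ∎

## 4. Comparison and anti-concentration inequalities for slab measures

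In this section $L\ge1$ is arbitrary, (F) holds, and $g\sim\mathcal N(0,1)$. When $x$ is fixed we write $\mu$, $Z$, $\psi(\alpha)$, $b$, $Q$ for short.

Put $[\theta]=\sqrt{\Psi(\theta)}$. This function is even and subadditive, since it is a multiple of the $L^2$ norm of $1-e^{i\langle\theta,X-X'\rangle}$. For some $c_0>0$,
$$[\theta]\lesssim|\theta|\ \text{ for all }\theta,\qquad [\theta]\gtrsim|\theta|\ \text{ for }|\theta|\le c_0.\tag{4.1}$$
No other information on the arithmetic of $X$ will be used.

The definition of $\mu$ gives
$$Z\hat\mu(\theta)=\mathbb E\exp\{-L^2\Psi(\theta+L^6gb)\}>0.\tag{4.2}$$
Taking $\theta=0$ and using (4.1), we get
$$Z\gtrsim L^{-7},\qquad \mu\lesssim L^7\pi_L.\tag{4.3}$$
All moments of $u/L$ under $\pi_L$ are bounded. We shall also use Fubini's identity, for finite measures and a symmetric matrix $A$:
$$\int\hat\mu_1(Au)\,\mu_2(du)=\int\hat\mu_2(Au)\,\mu_1(du).\tag{4.4}$$

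**Lemma 4.1.** *For all $\theta,\theta'\in\mathbb R^d$ and $\alpha,\alpha',s\in\mathbb R$:*

1. $\hat\mu(\theta)^2\hat\mu(\theta')^2\le\hat\mu(\theta+\theta')\,\hat\mu(\theta-\theta')$;
2. $\psi(\alpha)^2\psi(\alpha')^2\le\psi(\alpha-\alpha')$;
3. $\sqrt{1-\hat\mu(\theta)}\le L[\theta+sb]+|s|L^{-6}$, *and* $\int|u|^2\,d\mu\lesssim L^2$.

*Proof.* With $T=X-X'$,
$$\Psi(u+v)+\Psi(u-v)=\mathbb E\big(1-\cos\langle u,T\rangle\cos\langle v,T\rangle\big).\tag{4.5}$$

(1) Write $\hat\mu(u+v)\hat\mu(u-v)$ by (4.2), using the independent normal variables $(g_1+g_2)/\sqrt2$ and $(g_1-g_2)/\sqrt2$. Put $\beta=L^6b/\sqrt2$. By (4.5), the product is a positive constant times
$$\mathbb E_{g_1,g_2}\exp\big\{L^2\,\mathbb E_T\cos\langle u+g_1\beta,T\rangle\cos\langle v+g_2\beta,T\rangle\big\}.$$
Expanding the exponential shows that this is a positive semidefinite kernel in $(u,v)$. The Cauchy–Schwarz inequality for this kernel, at $u=(\theta+\theta')/2$ and $v=(\theta-\theta')/2$, is (1).

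(2) By (1) and the arithmetic–geometric mean inequality,
$$\int\cos\langle\theta,u\rangle\cos\langle\theta',u\rangle\,d\mu=\tfrac12\{\hat\mu(\theta+\theta')+\hat\mu(\theta-\theta')\}\ge\hat\mu(\theta)\hat\mu(\theta').$$
Take $\theta=\alpha Qv$ and $\theta'=\alpha'Qv'$, and integrate against $\mu(dv)\mu(dv')$. Using (1) again and Jensen's inequality,
$$\psi(\alpha)\psi(\alpha')\le\int\hat\mu(\alpha Qu)\hat\mu(\alpha'Qu)\,d\mu\le\int\hat\mu((\alpha-\alpha')Qu)^{1/2}\,d\mu\le\psi(\alpha-\alpha')^{1/2}.$$

(3) By (4.5), $\Psi(u+v)+\Psi(u-v)\le2\Psi(u)+2\Psi(v)$. Symmetrizing (4.2) in $g$ therefore gives $\hat\mu\ge e^{-L^2\Psi}$. This implies the second moment bound.

Shifting the normal density in (4.2), and using the evenness of $\Psi$, gives
$$Z\hat\mu(sb)=e^{-s^2L^{-12}/2}\,\mathbb E\big[e^{-L^2\Psi(L^6gb)}\cosh(sL^{-6}g)\big]\ge Ze^{-s^2L^{-12}/2}.$$
The function $\sqrt{1-\hat\mu}$ is even and subadditive, and $\theta=(\theta+sb)-sb$. The claim follows. ∎

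**Lemma 4.2.** *Let $U,V$ be independent with law $\nu^{*m}$, $m\ge L^2$. Put*
$$\mathcal B=\big|\mathbb E\,h_1(U)h_2(V)e^{i\alpha\langle U,QV\rangle}\big|,\qquad \mathcal H=\big(\mathbb E|h_1(U)|^2\,\mathbb E|h_2(V)|^2\big)^{1/2}.$$
*Then $\mathcal B\le\psi^0_L(x,\alpha)^{1/4}\mathcal H$. If each $h_j$ is supported in a slab $\{|\langle b,u\rangle-c_j|\le L^{-6}\}$, then $\mathcal B\lesssim Z\psi(\alpha)^{1/4}\mathcal H$.*

*Proof.* Let $W_j(u)=\exp\{-L^{12}(\langle b,u\rangle-c_j)^2/2\}$ and $\nu_j=W_j\nu^{*m}$. The Fourier representation of $W_j$, the bound $|\hat\nu|^m\le e^{-L^2\Psi}$ and (4.2) give $|\hat\nu_j|\le Z\hat\mu$.

Let $\mathcal T:L^2(\nu_2)\to L^2(\nu_1)$ have kernel $e^{i\alpha\langle u,Qv\rangle}$. Bounding $\mathcal T\mathcal T^*$ by its Hilbert–Schmidt norm, and using $\hat\mu\le1$,
$$\|\mathcal T\|_{\rm op}^4\le\iint|\hat\nu_2(\alpha Q(u-u'))|^2\,d\nu_1\,d\nu_1\le Z^2\iint\hat\mu(\alpha Q(u-u'))\,d\nu_1\,d\nu_1 .$$
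The last double integral equals $\int|\hat\nu_1(\alpha Qv)|^2\mu(dv)\le Z^2\psi(\alpha)$.

Since $W_j\ge e^{-1/2}$ on the $j$th slab, testing $\mathcal T$ on the functions $h_j/W_j$ proves the second claim. For the first claim take $W_j=1$, and replace $Z\mu$ by $\pi_L$. ∎

Call $x$ *regular* if $[sb(x)]>L^{-1/5}$ whenever $c_0/2\le|s|\le L^7$.

**Lemma 4.3.**

*(a) For $0<\gamma\le L^{-4/3}$, we have $\psi_L^0(x,\gamma)\lesssim(\gamma L^2)^{-r}$.*

*(b) For $L^{-4/3}\le\gamma\le1$, we have $\psi_L(x,\gamma)\lesssim L^{14}\gamma^{r/2}$.*

*(c) If $x$ is regular, then $Z_L(x)\lesssim L^{-7}$, and $\psi_L(x,\gamma)\lesssim(\gamma L^2)^{-r}$ for $0<\gamma\le L^{-4/3}$.*

*Proof.* All claims are trivial for bounded $L$. Let $\mu_*$ be $\pi_L$, or $\mu_{L,x}$ with $x$ regular. We first show that
$$\hat\mu_*(\theta)\lesssim e^{-cL^2|\Pi\theta|^2}+O(L^{-\infty}),\qquad|\theta|\le L^{-1/4}.\tag{4.6}$$
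For $\pi_L$ this follows from (4.1).

For $\mu_{L,x}$ use (4.2) with $s=L^6g$. The range $|s|>L^7$ has negligible probability. For $c_0/2\le|s|\le L^7$, regularity gives $[\theta+sb]\ge L^{-1/5}/2$, so this range is negligible too. For $|s|<c_0/2$, (4.1) gives
$$\Psi(\theta+sb)\gtrsim|\Pi\theta|^2+(s+\langle b,\theta\rangle)^2.$$
Hence $Z\hat\mu(\theta)\lesssim L^{-7}e^{-cL^2|\Pi\theta|^2}+O(L^{-\infty})$. With (4.3), this proves (4.6) and the bound on $Z$.

Let $K=\gamma L^2\le L^{2/3}$. Outside a set of negligible $\mu_*$-measure, $|u|\le L^{25/24}$, and so $|\gamma Qu|\le L^{-1/4}$. Let $\eta$ be a standard normal vector. Up to negligible terms, two applications of (4.6) give
$$\int\hat\mu_*(\gamma Qu)\,d\mu_*\lesssim\int e^{-cK^2|\Pi Qu|^2/L^2}d\mu_*=\mathbb E\,\hat\mu_*\big(\sqrt{2c}\,KQ\Pi\eta/L\big)\lesssim\mathbb E\,e^{-c'K^2|\Pi Q\Pi\eta|^2}\lesssim K^{-r}.$$
The second application is allowed because $K/L\le L^{-1/3}$. This proves (a) and (c).

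For (b), (4.3) and (4.4) give $\psi_L\lesssim L^{14}\psi_L^0$. Since $\hat\pi_L$ decreases with $L$, (4.4) shows that $\psi^0_L$ does too. Apply (a) with $\gamma^{-3/4}\le L$ in place of $L$. ∎

Fix a level set $\mathcal S=\{f=\text{const}\}\cap B(x_0,\delta/2)$, with surface measure $\varsigma$. All bounds below are uniform in the level. A *cell of size $\sigma\le1$* is a Borel subset of $\mathcal S$ of diameter at most $\sigma$.

The set $\mathcal S$ is covered by boundedly many graphs of bounded slope. Hence it splits into $O(\sigma^{1-d})$ cells of size $\sigma$, and each such cell splits into $O((\sigma/\sigma')^{d-1})$ cells of any size $\sigma'\le\sigma$.

**Lemma 4.4 (anti-concentration of the normal).** *For a cell $D$ of size $\sigma$, and for $\theta\in\mathbb R^d$, $s\ne0$, $\varepsilon>0$,*
$$\varsigma\{x\in D:[\theta+sb(x)]\le\varepsilon\}\lesssim\sigma^{d-1}\Big(\frac{\varepsilon}{\min(1,|s|\sigma)}\Big)^r.$$

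*Proof.* Splitting $D$ into cells of size $c\min(\sigma,1/|s|)$, we may assume that $\sigma$ and $|s|\sigma$ are below a small constant.

If $x,x'$ both lie in the set in question, then $[s(b(x)-b(x'))]\le2\varepsilon$. Also $|s(b(x)-b(x'))|\le c_0$, since $b$ is Lipschitz. By (4.1), $|b(x)-b(x')|\lesssim\varepsilon/|s|$.

Write $\mathcal S$ near $D$ as a graph over the tangent space at a point of $D$. The differential of $b$ along $\mathcal S$ at that point is $\Pi Q\Pi/|\nabla f|$. By (F), it is bounded below on an $r$-dimensional subspace $E$. As $\sigma$ is small, $|b(x)-b(x')|\gtrsim|x-x'|$ whenever $x,x'\in D$ lie over the same translate of $E$. Fubini's theorem bounds the measure by $C\sigma^{d-1-r}(\varepsilon/|s|)^r$. ∎

**Lemma 4.5 (comparison of scales).**
$$\int_{\mathcal S}\sup_{|\gamma|\le1}\big(\psi_L(x,\gamma)-\psi_{\sqrt L}(x,\gamma)\big)_+\,\varsigma(dx)\lesssim L^{-1/2}.$$

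*Proof.* Write $\mu_x=\mu_{L,x}$ and $\mu'_x=\mu_{\sqrt L,x}$. Call the pair $(x,\theta)$ *resonant* if
$$[\theta+sb(x)]\le L^{-3/4}\quad\text{for some }s\text{ with }L^{5/2}\le|s|\le L^7.$$
Let $\mathcal R(x,\theta)$ be the indicator of resonance. We claim that
$$\hat\mu_x(\theta)\le\hat\mu_x'(\theta)+CL^{-1/2}+\mathcal R(x,\theta).\tag{4.7}$$

Suppose the pair is not resonant. If $[\theta+sb]\le L^{-3/4}$ for some $|s|\le L^{5/2}$, then Lemma 4.1(3) at scale $\sqrt L$ gives
$$\sqrt{1-\hat\mu_x'(\theta)}\le L^{1/2}L^{-3/4}+L^{5/2}L^{-3}\le2L^{-1/4}.$$
Thus $\hat\mu'_x(\theta)\ge1-4L^{-1/2}$, and (4.7) follows. Otherwise $[\theta+sb]>L^{-3/4}$ for all $|s|\le L^7$. Then (4.2) and (4.3) give $\hat\mu_x(\theta)\lesssim L^7\{e^{-\sqrt L}+\mathbb P(|g|>L)\}$, and (4.7) follows again.

Let $D$ be a cell of size $\sigma=L^{-3}$. Take a net of $O(L^8)$ values of $s$, with mesh $L^{-3/4}$, in the resonant range. There $|s|\sigma\ge L^{-1/2}$. For every fixed $\theta$, Lemma 4.4 with $\varepsilon=CL^{-3/4}$ gives
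$$\int_D\mathcal R(x,\theta)\,\varsigma(dx)\lesssim\sigma^{d-1}L^{8-r/4}.\tag{4.8}$$

Fix $x_D\in D$ and a net of $O(L^3)$ values $\gamma_j$ in $[-1,1]$, with mesh $L^{-3}$. For $x\in D$ and $|\gamma|\le1$, the matrix $\gamma Q(x)$ is within $O(L^{-3})$ of one of the matrices $A_j=\gamma_jQ(x_D)$. By the second moment bound in Lemma 4.1(3), replacing $\gamma Q(x)$ by $A_j$ changes $\psi_L$ and $\psi_{\sqrt L}$ by $O(1/L)$.

Apply (4.7), then (4.4), then (4.7) once more. With (4.3) this yields
$$\int\hat\mu_x(A_ju)\,d\mu_x\le\int\hat\mu_x'(A_ju)\,d\mu_x'+CL^{-1/2}+CL^7\int\mathcal R(x,A_ju)\,(\pi_L+\pi_{\sqrt L})(du).$$
Neither $A_j$ nor $\pi_L+\pi_{\sqrt L}$ depends on $x\in D$. By (4.8), the last term, summed over $j$ and integrated over $D$, is $O(\sigma^{d-1}L^{18-r/4})$. Summation over the cells proves the lemma. ∎

**Theorem 4.6.** $\displaystyle\int_{\mathcal S}Z_L(x)J_L(x)\,\varsigma(dx)\lesssim L^{-9}$.

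*Proof.* **Step 1: iteration.** Let $L^{-4/3}\le\eta\le1/2$, and put $L_j=L^{2^{-j}}$. Let $j\ge0$ be the smallest index with $L_j\le\eta^{-82}$. If $j\ge1$, then $L_j>\eta^{-41}$ and $\sum_{i<j}L_i^{-1/2}\le2\eta^{41}$. In all cases $\eta\ge L_j^{-4/3}$.

Apply Lemma 4.5 at the scales $L_0,\dots,L_{j-1}$, and Lemma 4.3(b) at the scale $L_j$. This gives
$$\int_{\mathcal S}\sup_{\eta\le\gamma\le2\eta}\psi_L(x,\gamma)\,\varsigma(dx)\lesssim\eta^{41}+\eta^{r/2-14\cdot82}\lesssim\eta^{41},$$
since $1200-1148\ge41$. Summing over dyadic $\eta$, we see that
$$H(x)=C+\sup_{L^{-4/3}\le\gamma\le1}\gamma^{-40}\psi_L(x,\gamma)$$
satisfies $\int H\,d\varsigma\lesssim1$. For regular $x$ and a large enough $C\ge1$, Lemma 4.3(c) gives
$$\psi_L(x,\gamma)\le H(x)\{\gamma^{40}+(\gamma L^2)^{-40}\},\qquad0<\gamma\le1.\tag{4.9}$$

**Step 2: separation of peaks.** Fix a regular $x$ and $\rho\in(0,1]$. Put
$$E_\rho=\{\alpha\in[1/L,1]:\psi(\alpha)\ge\rho\},\qquad t=(2H(x)/\rho^4)^{1/40}.$$
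By (4.9), $E_\rho\subset[1/t,1]$. If $\alpha,\alpha'\in E_\rho$, then $\psi(\alpha-\alpha')\ge\rho^4$ by Lemma 4.1(2). Hence, by (4.9), either $|\alpha-\alpha'|\le tL^{-2}$ or $|\alpha-\alpha'|\ge1/t$.

Each interval $[i/t,(i+1)/t)$ therefore meets $E_\rho$ in a set of measure at most $tL^{-2}$. It follows that
$$\int_{E_\rho}\frac{d\alpha}\alpha\le\sum_{1\le i\le t}\frac ti\,tL^{-2}\lesssim t^{9/4}L^{-2}\lesssim H(x)\,\rho^{-9/40}L^{-2}.$$
Integrate against $\tfrac14\rho^{-3/4}\,d\rho$ over $(0,1]$. Since $3/4+9/40<1$, we get $J_L(x)\lesssim H(x)L^{-2}$. Together with $Z_L(x)\lesssim L^{-7}$, this shows that the regular points contribute $O(L^{-9})$.

**Step 3: irregular points.** Take a net of $O(L^8)$ values of $s$, with mesh $L^{-1/5}$, in $c_0/2\le|s|\le L^7$. Lemma 4.4, with $\theta=0$ and cells of fixed size, shows that the irregular points have measure $O(L^{8-r/5})$. On this set $Z_LJ_L\le1+\log L$, so its contribution is also $O(L^{-9})$. ∎

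## Appendix A. Auxiliary results

**Lemma A.1.** *There are functions $\Phi_\pm$ on $\mathbb R$ with $\Phi_-\le\mathbf 1_{(-\infty,0)}\le\mathbf 1_{(-\infty,0]}\le\Phi_+$. Their derivatives are Schwartz functions with Fourier transforms supported in $[-1,1]$. The differences $\Phi_\pm-\mathbf 1_{(-\infty,0]}$ decrease faster than any power.*

*Proof.* Let $\kappa$ be a Schwartz probability density with $\hat\kappa$ supported in $[-1,1]$. Put $h(s)=\int_{|t|\ge|s|-1}\kappa(t)\,dt$. Then $(h*\kappa)(s)\ge c\int_{|t|\ge|s|}\kappa(t)\,dt$. Take $\Phi_\pm=\mathbf 1_{(-\infty,0]}*\kappa\pm c^{-1}h*\kappa$. ∎

Let $\mathfrak n$ be the $\mathcal N(0,\operatorname{Cov}X)$ density, and let $p_1$ be the odd cubic polynomial of the first Edgeworth correction. Put
$$e_n(y)=n^{-d/2}\big\{(1+n^{-1/2}p_1)\mathfrak n\big\}(y/\sqrt n),\qquad \varpi(y)=n^{-d/2}(1+|y|/\sqrt n)^{-d-1}.$$
Clearly $|e_n|\lesssim\varpi$.

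**Lemma A.2.** *For $n/2\le n'\le n$, we have $\nu^{*n'}(B(y,1))\lesssim\varpi(y)$. If $R\ge n^{1/4}$ and the derivatives of $h$ of each order $j\ge0$ are $O(R^{-j/8})$, then*
$$\int h\,d\nu^{*n}=\int he_n\,dy+O(1/n).$$

*Proof.* By (4.1) and Esseen's concentration inequality, $\nu^{*m}$ gives mass $O(m^{-d/2})$ to every unit ball. Split the sum into two halves. If the sum lies in $B(y,1)$, one half has norm at least $(|y|-1)/2$. Apply Markov's inequality to that half and the concentration bound to the other. This proves the first claim.

For the second claim, take a Schwartz function $\kappa$ on $\mathbb R^d$ such that $\hat\kappa=1$ near the origin and $\hat\kappa$ is supported in a small ball. Taylor's formula gives $h-h*\kappa=O(R^{-\infty})$.

By the standard expansion of the characteristic function and its derivatives [3, Section 9], on the support of $\hat\kappa(t/\sqrt n)$ the derivatives of order at most $d+1$ of $\hat\nu^n(t/\sqrt n)-\hat e_n(t/\sqrt n)$ are $O(n^{-1}e^{-c|t|^2})$. Fourier inversion gives $|\kappa*(\nu^{*n}-e_n)|\lesssim\varpi/n$, which is integrable with integral $O(1/n)$. ∎

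**Lemma A.3.** *In the notation of Section 3.4, uniformly in $t$,*
$$\int_{\|G\|\le t\sqrt n}e_n\,dy=\mathbb P(\|\xi\|\le t)+O(1/n).$$

*Proof.* For $|\varepsilon|\le1$, let $\mathfrak n_\varepsilon$ be the density of the image of $(1+\varepsilon p_1)\mathfrak n$ under $x\mapsto\tilde\phi(\varepsilon x)/\varepsilon$. The inverse of this map is $z\mapsto\int_0^1D\tilde\phi^{-1}(s\varepsilon z)\,z\,ds$. It is smooth in $\varepsilon$, its derivatives grow polynomially in $z$, and its norm is at least $c|z|$. Hence $|\partial_\varepsilon^2\mathfrak n_\varepsilon(z)|\lesssim e^{-c|z|^2}$.

Moreover $\mathfrak n_{-\varepsilon}(-z)=\mathfrak n_\varepsilon(z)$. The integral of $\mathfrak n_\varepsilon$ over a symmetric set is thus an even function of $\varepsilon$ with uniformly bounded second derivative. Take the set $\{\|(z_1,\dots,z_q)\|\le t\}$, and compare $\varepsilon=n^{-1/2}$ with $\varepsilon=0$. ∎
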